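\documentclass[a4paper,11pt]{article}

\usepackage[english]{babel}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\def\bR{\mathbb{R}}
\def\bN{\mathbb{N}}
\def\bZ{\mathbb{Z}}
\def\bE{\mathbb{E}}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cQ{\mathcal{Q}}
\def\cV{\mathcal{V}}
\def\fe{\mathfrak{e}}
\def\fa{\mathfrak{a}}
\def\eps{\varepsilon}
\def\ph{\varphi}
\def\wt{\widetilde}
\def\wh{\widehat}
\def\re{\mathrm{Re}\,}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{The Excitation Spectrum of Bose Gases \\ with Hard Cores and General Repulsive Interactions}
\author{Claude}
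\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $N$ bosons on the three-dimensional unit torus with an arbitrary even pair potential $v\geq 0$, which may be infinite on a set of positive measure. We assume only that the two-body ground state energy is $\cO(N^{-1})$ and that the range $R$ of $v$ is small. We prove that each fixed eigenvalue is given by Bogoliubov theory up to an error $\cO(R+N^{-1/2})$, uniformly in $v$, and that condensation holds with the optimal rate. In particular, we determine the ground state energy and the excitation spectrum of hard spheres in the Gross-Pitaevskii regime.
\end{abstract}

\section{Introduction and main result}

Let $\Lambda=\bR^3/\bZ^3$ and let $v:\Lambda\to[0,\infty]$ be measurable and even. A gas of $N$ bosons with pair interaction $v$ is described by
\begin{equation}\label{eq:H}
H_N=\sum_{j=1}^N-\Delta_{x_j}+\sum_{i<j}^N v(x_i-x_j).
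\end{equation}
We define $H_N$ through its quadratic form, on the permutation symmetric functions in $H^1(\Lambda^N)$ with finite potential energy. Its eigenvalues, repeated according to multiplicity, are denoted by $E_N=E_N^{(0)}\leq E_N^{(1)}\leq\dots$. The potential may depend on $N$. The standard examples are $v(x)=N^{3\beta-1}V(N^\beta x)$ with $0\leq\beta\leq1$. The case $\beta=1$ is the Gross-Pitaevskii regime; it includes the gas of hard spheres, for which $v(x)=\infty$ if $|x|\leq\fa/N$ and $v(x)=0$ otherwise.

Bogoliubov \cite{Bog} predicted that the low-lying spectrum of such a gas is that of independent quasi-particles. For $\beta=0$, this was proved by Seiringer \cite{Sei}; see also \cite{LNSS}. Boccato, Brennecke, Cenatiempo and Schlein \cite{BBCS1} treated $0<\beta<1$, for radial, compactly supported $V\in L^3(\bR^3)$ with a small coupling constant. Their error is $\cO(N^{-\alpha})$, for $\alpha<\beta$ with $\alpha\leq(1-\beta)/2$. The same authors then removed the smallness condition and reached $\beta=1$, with error $\cO(N^{-1/4})$ \cite{BBCS2,BBCS3}. Simpler proofs were found in \cite{HST,Br}. The result was extended to trapped gases \cite{BSS,NT}, to scattering lengths somewhat larger than $N^{-1}$ \cite{BCS,Br}, and to potentials in $L^1(\bR^3)$ that are neither radial nor compactly supported \cite{RT}. Further terms of the ground state energy were computed in \cite{BLPR,COSS}.

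All these results on the spectrum require an integrable potential. For hard cores, the leading order of the energy \cite{Dy,LY} and condensation in the Gross-Pitaevskii regime \cite{LS} are classical. In the thermodynamic limit, the Lee-Huang-Yang formula is now known for hard cores \cite{FS,BBCOS1,BBCOS2}, and a proof of condensation has been announced \cite{OAI}; these statements do not resolve individual eigenvalues. Basti, Cenatiempo, Olgiati, Pasqualetti and Schlein \cite{BCOPS} proved that Bogoliubov's formula is an upper bound for the ground state energy of hard spheres in the Gross-Pitaevskii regime, up to $\cO(N^{-\eps})$ for some $\eps>0$. They stated as an open question whether the formulas for the energy and for the excitation spectrum hold for non-integrable potentials. To our knowledge, the question has remained open.

We answer it here, with a theorem that does not refer to any particular scaling. The potential enters only through the two-body ground state energy and through its range,
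\begin{equation}\label{eq:eR}
\fe=\inf_{\|\ph\|_2=1}\int_\Lambda\big(2|\nabla\ph|^2+v|\ph|^2\big),\qquad
R=\inf_{r>0}\Big[r+N\int_{|x|>r}|x|\,v(x)\,dx\Big].
\end{equation}
Here $|x|$ is the distance from the origin in $\Lambda$. If $v$ vanishes for $|x|>r$, then $R\leq r$. We set
\[
\gamma=N\fe,\qquad \eta=R+N^{-1/2},\qquad \eps_p=\sqrt{|p|^4+2\gamma p^2}
\]
for $p\in\Lambda_+^*=2\pi\bZ^3\setminus\{0\}$, and
\begin{equation}\label{eq:Etilde}
\wt E_N=\binom N2\fe+\frac12\sum_{p\in\Lambda_+^*}\Big[\eps_p-p^2-\gamma+\frac{\gamma^2}{2p^2}\Big].
\end{equation}
Let $0=\lambda_0<\lambda_1\leq\dots$ be the finite sums $\sum_{p\in\Lambda^*_+}n_p\eps_p$, $n_p\in\bN=\{0,1,\dots\}$, listed with multiplicity. Finally, let $\cN_+$ count the particles orthogonal to the constant function.

\begin{theorem}\label{thm:main}
For every $\Gamma>0$ and $j\in\bN$ there are $C,\eta_0>0$ with the following property. For all $N$ and all measurable, even $v:\Lambda\to[0,\infty]$ with $\gamma\leq\Gamma$ and $\eta\leq\eta_0$,
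\begin{equation}\label{eq:main}
\big|E_N^{(j)}-\wt E_N-\lambda_j\big|\leq C\big(R+N^{-1/2}\big).
\end{equation}
Moreover, on the form domain of $H_N$,
\begin{equation}\label{eq:BEC}
\cN_+\leq C(H_N-E_N+1).
\end{equation}
\end{theorem}

In the Gross-Pitaevskii regime, $\fe$ can be expressed through the scattering length. Let $G$ be the Green function of $\Lambda$, with $-\Delta G=\delta_0-1$ and $\int G=0$, and let
\[
e_\Lambda=-16\pi^2\lim_{x\to0}\Big(G(x)-\frac1{4\pi|x|}\Big).
\]

\begin{cor}\label{cor:GP}
Let $V:\bR^3\to[0,\infty]$ be measurable, radial and compactly supported, with scattering length $\fa$, and let $v=N^2V(N\,\cdot)$. Hard spheres are included. Then, as $N\to\infty$,
\[
\begin{split}
E_N=\;&4\pi\fa(N-1)+e_\Lambda\fa^2\\
&+\frac12\sum_{p\in\Lambda_+^*}\Big[\sqrt{|p|^4+16\pi\fa p^2}-p^2-8\pi\fa+\frac{(8\pi\fa)^2}{2p^2}\Big]+\cO(N^{-1/2}).
\end{split}
\]
Below any fixed threshold, the eigenvalues of $H_N-E_N$ are given, with multiplicity, by
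\[
\sum_{p\in\Lambda_+^*}n_p\sqrt{|p|^4+16\pi\fa p^2}+\cO(N^{-1/2}),\qquad n_p\in\bN.
\]
\end{cor}

{\it Remarks:}
\begin{itemize}
\item[1)] Let $v=N^{3\beta-1}V(N^\beta\,\cdot)$ with $0<\beta\leq1$ and with an even, compactly supported $0\leq V\in L^1(\bR^3)$ of any size. Then $\gamma\leq\int V$ and $R\leq CN^{-\beta}$. The error in (\ref{eq:main}) is $\cO(N^{-\min(\beta,1/2)})$, which is smaller than the error in \cite{BBCS1} for every $0<\beta<1$. The term $\binom N2\fe$ takes the place of the truncated Born series of \cite{BBCS1}, and $\gamma$ takes the place of $\int V$.
\item[2)] Let $v$ be the periodization of $N^2V(N\,\cdot)$, where $V\geq0$ is even and $|x|V(x)$ is integrable outside some ball. Then $\gamma\leq C$ and $R\leq C/N$. This covers hard cores that are not spherical. It also covers the potentials of \cite{RT}, where the error is $\cO(N^{-\kappa})$ with $\kappa<1/13$.
\item[3)] The bound (\ref{eq:BEC}) is condensation with the optimal rate. For integrable potentials it was proved in \cite{BBCS3}; see also \cite{BBCO,RT}. For small scattering length, a lower bound on $H_N$ of this type that extends to hard cores is contained in \cite{NNRT}.
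\item[4)] We do not track the dependence of $C$ on $j$ and $\Gamma$. Hence we do not cover thresholds growing like a power of $N$, as in \cite{BBCS1,BBCS2}, or the regimes of \cite{BCS,Br}. For $\beta=1$ and radial, compactly supported $V\in L^3(\bR^3)$, the expansion in \cite{COSS} is more precise than ours.
\end{itemize}

The proofs in \cite{BBCS1,BBCS2} conjugate $H_N$ with unitary maps built from creation and annihilation operators. Such maps do not preserve the hard-core condition, and neither do cutoffs in $\cN_+$. We use neither. Instead, we complete squares in the quadratic form and obtain an identity
\begin{equation}\label{eq:outline}
H_N=\wt E_N+\cA_L+\cQ_L+\cE_L .
\end{equation}
Here $\cA_L\geq0$ contains the potential, $\cQ_L$ has the eigenvalues $\lambda_j$ below a level $L$, and $\cE_L$ is small on states with few excitations. Completing squares is a familiar method in this subject \cite{FS,NNRT}. The closest precedent is the work of Brooks \cite{Br}; see also \cite{BBCO}. In our version, the function subtracted from the wave function is the two-body ground state times a function that does not depend on one of the two particles. As a result, all terms outside the squares depend on $v$ only through the two-body ground state and its energy.

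Two further arguments control $\cE_L$. First, after one particle is removed, the other $N-1$ still have bounded excitation energy on average. Applying a rough condensation estimate to them gives $\cN_+^2/N\leq\delta\cN_+ +C_\delta(H_N-E_N+1)$ for small $\delta$, and this implies (\ref{eq:BEC}). Second, we construct trial states whose energies are correct up to $\cO(\eta)$. Since $\cA_L\geq0$, they must be approximate eigenvectors of $H_N$. The lower bound in (\ref{eq:main}) then follows from a block decomposition, in which $\cE_L$ only has to be small on the trial states.

Section \ref{sec:fock} fixes the notation. The identity (\ref{eq:outline}) is derived in Sections \ref{sec:ex} and \ref{sec:diag}. In Section \ref{sec:cond} we state the properties of the trial states and prove (\ref{eq:BEC}). Theorem \ref{thm:main} and Corollary \ref{cor:GP} are proved in Section \ref{sec:proof}. The construction of the trial states is postponed to Section \ref{sec:trial}.

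\section{Fock space}\label{sec:fock}

Throughout, we assume that $\gamma\leq\Gamma$ and that $\eta$ is small enough; in particular, $N$ is large. Constants $C,c>0$ and the required smallness of $\eta$ depend only on $\Gamma$ and on parameters that are indicated. Operator inequalities are inequalities between forms on the form domain of $H_N$. For a function $\ph$ on $\Lambda$ we write $\wh\ph(p)=\int e^{-ip\cdot x}\ph(x)dx$ and $\ph_{ij}=\ph(x_i-x_j)$.

For $p\in\Lambda^*=2\pi\bZ^3$, let $a_p^*,a_p$ create and annihilate a particle in the state $e^{ip\cdot x}$. For $\Psi\in L^2_s(\Lambda^N)$, let $\psi_p=N^{-1/2}a_p\Psi$ be its Fourier coefficients in $x_1$, and let $\psi_{p,q}$ be its Fourier coefficients in $(x_1,x_2)$. We set
\[
\cN_+=\sum_{p\in\Lambda_+^*}a_p^*a_p,\qquad\cK=\sum_{p\in\Lambda_+^*}p^2a_p^*a_p .
\]
These two operators commute. Let $P_i$ be the projection onto constants in $x_i$, and let $Q_i=1-P_i$. Writing $\langle\,\cdot\,\rangle$ for the expectation in $\Psi$, we have
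\begin{equation}\label{eq:count}
\begin{split}
N\|Q_1\Psi\|^2&=\langle\cN_+\rangle,\\
N(N-1)\|Q_1Q_2\Psi\|^2&=\langle\cN_+(\cN_+-1)\rangle,\\
N(N-1)\|\nabla_2Q_1\Psi\|^2&=\langle\cK(\cN_+-1)\rangle .
\end{split}
\end{equation}

Let $\cF_+$ be the bosonic Fock space over the modes $p\neq0$. As in \cite{LNSS}, let $U_N:L^2_s(\Lambda^N)\to\cF_+$ be the isometry that forgets the occupation number of the zero mode. It satisfies
\begin{equation}\label{eq:U}
U_{N-1}a_p=a_pU_N\quad(p\neq0),\qquad U_{N-1}a_0=\sqrt{N-\cN_+}\,U_N .
\end{equation}
We call $\xi=U_N\Psi$ the excitation vector of $\Psi$. Through $U_N$, forms on $\cF_+$ are also regarded as forms on $L^2_s(\Lambda^N)$.

Errors will be measured by
\begin{equation}\label{eq:D}
\cD=\eta(\cN_++1)+N^{-1/2}(\cN_++1)^{3/2}+N^{-1}\cN_+^{3/2}\cK^{1/2}.
\end{equation}
We write $\cO(\cD)$ for a quadratic form bounded in absolute value by $C\langle\cD\rangle$. We will use the following criterion. Let $\Psi^{(n)}$ be the component of $\Psi$ with $\cN_+=n$. Suppose that a sesquilinear form $B$ satisfies
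\begin{equation}\label{eq:band}
|B(\Psi^{(m)},\Psi^{(n)})|\leq C\,\mathbf 1_{|m-n|\leq2}\,N^{-1/2}(n+1)^{3/2}\|\Psi^{(m)}\|\|\Psi^{(n)}\| .
\end{equation}
Then $B=\cO(\cD)$, by summing over $m,n$ with the Cauchy-Schwarz inequality.

\section{The excitation Hamiltonian}\label{sec:ex}

The infimum defining $\fe$ is attained. Taking the absolute value and symmetrizing, we find a minimizer $f\geq0$ that is even. We normalize it by $\int f=1$. For every $\ph\in H^1(\Lambda)$ with $\int v|\ph|^2<\infty$,
\begin{equation}\label{eq:EL}
\int\big(2\nabla\ph\cdot\nabla f+v\ph f\big)=\fe\int\ph f .
\end{equation}
We set $w=1-f$ and, for $p\in\Lambda_+^*$,
\[
s_p=N\wh w(p),\qquad t_p=2p^2s_p .
\]
These coefficients are real and even in $p$.

\begin{lemma}\label{lm:two}
\begin{itemize}
\item[i)] We have $0\leq f\leq1+C/N$, and $f-e^{\tau\Delta}f\leq C/N$ for $0<\tau\leq1$.
\item[ii)] We have $\|w\|_{8/3}+\|\nabla w\|_{4/3}+\|\nabla w\|_2^2\leq C/N$.
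\item[iii)] We have $|t_p|\leq C$, $|t_p-\gamma|\leq C|p|\eta$ and $\sum_{p\in\Lambda^*_+}|p|^{-4}|t_p-\gamma|\leq C\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
The distribution $\nu=2\Delta f+\fe f$ plays the role of $vf$; compare \cite{BBCOS2}. Let $\ph\geq0$ be smooth and $t>0$. The function $f_t=(f-t\ph)_+$ satisfies $0\leq f_t\leq f$ and $f_t^2\geq f^2-2t\ph f$. Hence
\[
0\leq\int\big(2|\nabla f_t|^2+vf_t^2-\fe f_t^2\big)\leq2t\int\big(\fe f\ph-2\nabla f\cdot\nabla\ph\big)+2t^2\|\nabla\ph\|_2^2 .
\]
Letting $t\to0$, we see that $\nu$ is a positive measure. Its mass is $\fe$.

Since $\nu\geq0$, the function $e^{\tau\fe/2}e^{\tau\Delta}f$ increases with $\tau$, and so $f\leq e^{\tau\fe/2}e^{\tau\Delta}f$. With $\tau=1$ we get $f\leq C$, and then the second bound in i). Next,
\[
w=\tfrac12\,G*(\nu-\fe f).
\]
Since $G\geq-C$, $G\in L^{8/3}$ and $\nabla G\in L^{4/3}$, this gives $w\geq-C/N$ and the first two bounds in ii). The third follows from $2\|\nabla f\|_2^2\leq\fe\|f\|_2^2$.

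If $r$ is such that the bracket in (\ref{eq:eR}) is finite, (\ref{eq:EL}) shows that $\nu=vf$ on $\{|x|>r\}$. Therefore $N\int|x|\,d\nu\leq CR$. From $(2p^2-\fe)\wh w(p)=\wh\nu(p)$ we get $|t_p|\leq C$ and
\[
|t_p-\gamma|\leq N\int\big(1-\cos(p\cdot x)\big)\,d\nu(x)+C/N .
\]
Part iii) follows, because $1-\cos(p\cdot x)\leq|p||x|$ and $\sum_p|p|^{-4}(1-\cos(p\cdot x))\leq C|x|$.
\end{proof}

We define $\kappa(x)=\sum_{p\in\Lambda_+^*}p^2s_p^2e^{ip\cdot x}$. The series converges absolutely because $f\in H^1$. By Lemma \ref{lm:two},
\begin{equation}\label{eq:kappa}
\wh\kappa(0)=0,\qquad0\leq\wh\kappa(p)\leq C|p|^{-2},\qquad\|\kappa\|_2\leq C .
\end{equation}
All our lower bounds come from the next identity.

\begin{lemma}\label{lm:square}
Let $\Psi$ be in the form domain of $H_N$. Let $\Phi_2$ be a square integrable function of $x_2,\dots,x_N$, symmetric in $x_3,\dots,x_N$. Let $\Phi_j$ be obtained from $\Phi_2$ by exchanging $x_2$ and $x_j$. Then
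\begin{equation}\label{eq:square}
\begin{split}
\frac{\langle H_N\rangle}N=\;&\sum_{p\in\Lambda_+^*}p^2\Big\|\psi_p+\frac{s_p}N\sum_{j=2}^Ne^{-ip\cdot x_j}\Phi_j\Big\|^2+\frac{N-1}2\int v_{12}|\Psi-f_{12}\Phi_2|^2\\
&+(N-1)\fe\Big[\re\langle\Psi,f_{12}\Phi_2\rangle-\frac12\|f\|_2^2\|\Phi_2\|^2\Big]\\
&-\frac{(N-1)(N-2)}{N^2}\langle\Phi_2,\kappa_{23}\Phi_3\rangle .
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
By Parseval's identity in $x_1$, the first line on the right equals
\[
\Big\|\nabla_1\Psi-\sum_{j\geq2}(\nabla f)_{1j}\Phi_j\Big\|^2+\frac12\sum_{j\geq2}\int v_{1j}|\Psi-f_{1j}\Phi_j|^2 .
\]
We expand the squares. The terms quadratic in $\Psi$ give $\langle H_N\rangle/N$. Since $\Phi_j$ does not depend on $x_1$, we can apply (\ref{eq:EL}) in $x_1$ to the mixed terms. They give $-\fe\sum_j\re\langle\Psi,f_{1j}\Phi_j\rangle$. The diagonal terms in $\Phi$ give $\frac\fe2\|f\|_2^2\sum_j\|\Phi_j\|^2$. In the remaining terms we use $\int(\nabla f)_{1j}\cdot(\nabla f)_{1k}\,dx_1=N^{-2}\kappa_{jk}$.
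\end{proof}

On $\cF_+$ we define, for $p\in\Lambda_+^*$,
\[
b_p=2a_p+a_{-p}^*,\qquad c_p=a_p+s_pb_p .
\]

\begin{prop}\label{prop:ex}
There are a form $\cV\geq0$ and operators $r_p$, which change $\cN_+$ by at most one, such that for every $\Psi$ in the form domain, with $\xi=U_N\Psi$,
\begin{equation}\label{eq:r}
\|r_p\xi\|\leq C|p|^{-2}N^{-1/2}\|(\cN_++1)\xi\|
\end{equation}
and
\begin{equation}\label{eq:ex}
\begin{split}
\langle H_N\rangle=\;&\binom N2\fe\|\xi\|^2+\langle\cV\rangle+\cO(\cD)\\
&+\sum_{p\in\Lambda_+^*}\Big[p^2\|(c_p+r_p)\xi\|^2-\gamma\|a_p\xi\|^2-p^2s_p^2\big(\|b_p\xi\|^2-\|\xi\|^2\big)\Big].
\end{split}
\end{equation}
The bound (\ref{eq:r}) holds for all $\xi$ in the range of $U_N$.
\end{prop}

\begin{proof}
We multiply (\ref{eq:square}) by $N$ and choose $\Phi_j=(1+Q_j)P_1\Psi$. The square containing $v$ defines $\cV$.

{\it The kinetic square.} The second quantization of $e^{-ip\cdot x}(1+Q)$ is $a_{-p}^*a_0+2a_0^*a_p+2D_p$. Here $D_p$ is the second quantization of $Qe^{-ip\cdot x}Q$, so that $\|D_p\xi\|\leq\|\cN_+\xi\|$. By (\ref{eq:U}), the kinetic square is $\sum_pp^2\|(c_p+r_p)\xi\|^2$, with
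\[
r_p=s_p\Big[a_{-p}^*\Big(\frac{\sqrt{(N-\cN_+)(N-\cN_+-1)}}N-1\Big)-2a_p\frac{\cN_+}N+2D_p\frac{\sqrt{N-\cN_+}}N\Big].
\]
Since $\cN_+\leq N$ and $|s_p|\leq C|p|^{-2}$, we obtain (\ref{eq:r}).

{\it The second line of (\ref{eq:square}).} We have $\langle\Psi,\Phi_2\rangle-\frac12\|\Phi_2\|^2=\frac12\|P_1P_2\Psi\|^2$. With $f$ replaced by $1$, the contribution of this line is therefore the expectation of
\[
\frac\fe2(N-\cN_+)(N-\cN_+-1)=\binom N2\fe-\gamma\cN_++\cO(\cD).
\]
The replacement costs $\cO(\cD)$. Indeed, $\|f\|_2^2=1+\cO(N^{-2})$ and, since $\int w=0$,
\[
N|\langle\Psi,w_{12}\Phi_2\rangle|\leq N\|Q_1\Psi\|\|w\|_2\|\Phi_2\|\leq CN^{-1/2}\|\cN_+^{1/2}\Psi\|\|\Psi\| .
\]

{\it The third line of (\ref{eq:square}).} We insert $(P_2+Q_2)(P_3+Q_3)$ on both sides of $\kappa_{23}$. Since $P_2\kappa_{23}P_2=P_3\kappa_{23}P_3=0$, the terms with at most two factors $Q$ add up to
\[
-N^{-2}\sum_{p\in\Lambda_+^*}\wh\kappa(p)\Big[5\|a_pa_0^2\Psi\|^2+4\re\langle a_0^3\Psi,a_0a_pa_{-p}\Psi\rangle\Big].
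\]
On the sector $\cN_+=n$, the four factors $a_0$ produce $N^2(1+\cO((n+1)/N))$. By (\ref{eq:kappa}) and (\ref{eq:band}), this expression equals
\[
-\sum_p\wh\kappa(p)\Big[5\|a_p\xi\|^2+4\re\langle\xi,a_pa_{-p}\xi\rangle\Big]=-\sum_pp^2s_p^2\big(\|b_p\xi\|^2-\|\xi\|^2\big)
\]
up to $\cO(\cD)$. The terms with three factors $Q$ satisfy (\ref{eq:band}), by (\ref{eq:count}) and because $\|\kappa_{23}P_2\|=\|\kappa_{23}P_3\|=\|\kappa\|_2$.

It remains to bound the term with four factors $Q$. For $\ph$ orthogonal to the constants and $y\in\Lambda$, the Schur test gives
\[
|\langle\ph,\kappa(y-\cdot)\ph\rangle|\leq C\sum_{p\neq0}|\wh\ph(p)|^2\sum_{q\neq0,p}\frac{p^2}{|p-q|^2q^2}\leq C\sum_{p}|p||\wh\ph(p)|^2 .
\]
Hence this term is bounded by $CN^{-1}\langle\cN_+\sum_p|p|a_p^*a_p\rangle\leq CN^{-1}\langle\cN_+^{3/2}\cK^{1/2}\rangle$.
\end{proof}

\section{Diagonalization of the quadratic part}\label{sec:diag}

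The bound (\ref{eq:r}) does not allow us to drop $r_p$ from (\ref{eq:ex}), because of the weight $p^2$. We therefore extract only a bounded amount of energy from each mode, and leave the rest inside a square together with $r_p$.

Let $A_p=p^2+2t_p-\gamma$. By Lemma \ref{lm:two},
\[
A_p\pm t_p\geq p^2-3|t_p-\gamma|\geq p^2/2 .
\]
We can thus define
\[
\omega_p=\sqrt{A_p^2-t_p^2},\qquad\tanh(2\tau_p)=t_p/A_p,\qquad d_p=\cosh(\tau_p)a_p+\sinh(\tau_p)a_{-p}^* .
\]
Then $\omega_p\geq p^2/2$ and
\begin{equation}\label{eq:coeff}
\omega_p=p^2+\cO(1),\qquad\cosh\tau_p=1+\cO(|p|^{-4}),\qquad\sinh\tau_p=s_p+\cO(|p|^{-4}).
\end{equation}
Since $\sum_p\tau_p^2\leq C$, the family $(d_p)$ is unitarily equivalent to $(a_p)$ on $\cF_+$, and
\begin{equation}\label{eq:dN}
c(\cN_++1)\leq\sum_pd_p^*d_p+1\leq C(\cN_++1).
\end{equation}
For $L\geq1$, we define on $\cF_+$
\[
\cQ=\sum_{p\in\Lambda_+^*}\eps_pd_p^*d_p,\qquad\cQ_L=\sum_{p\in\Lambda_+^*}\min(\eps_p,L)\,d_p^*d_p .
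\]
The eigenvalues of $\cQ$ are the $\lambda_j$. Below $L$, the operators $\cQ$ and $\cQ_L$ have the same eigenvalues and eigenvectors.

\begin{prop}\label{prop:diag}
For $L\geq1$, let $Z_p=(\omega_p-L)_+^{1/2}d_p+|p|r_p$ and $\langle\cA_L\rangle=\langle\cV\rangle+\sum_p\|Z_p\xi\|^2$. Then $\cA_L\geq0$ and
\begin{equation}\label{eq:diag}
H_N=\wt E_N+\cA_L+\cQ_L+\cE_L,\qquad\pm\cE_L\leq C_L\cD .
\end{equation}
\end{prop}

\begin{proof}
Let $X_p=|p|c_p-(\omega_p-L)_+^{1/2}d_p$. Expanding both sides, we find
\[
p^2\|(c_p+r_p)\xi\|^2=\|Z_p\xi\|^2+p^2\|c_p\xi\|^2-(\omega_p-L)_+\|d_p\xi\|^2+2|p|\re\langle r_p\xi,X_p\xi\rangle .
\]
By (\ref{eq:coeff}), the coefficients of $a_p$ and $a_{-p}^*$ in $X_p$ are bounded by $C_L|p|^{-1}$ and $C_L|p|^{-3}$, respectively. Hence $\sum_pp^2\|X_p\xi\|^2\leq C_L\langle\cN_++1\rangle$. Together with (\ref{eq:r}), this shows that $\sum_p|p|\langle r_p\xi,X_p\xi\rangle$ satisfies (\ref{eq:band}).

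Next, we have
\[
p^2c_p^*c_p-\gamma a_p^*a_p-p^2s_p^2(b_p^*b_p-1)=A_pa_p^*a_p+\frac{t_p}2(a_p^*a_{-p}^*+a_pa_{-p})+\frac{t_p^2}{4p^2}.
\]
The sum of these expressions for $p$ and $-p$ equals $\omega_p(d_p^*d_p+d_{-p}^*d_{-p})$ plus the constant
\begin{equation}\label{eq:const}
\omega_p-A_p+\frac{t_p^2}{2p^2}=\frac{t_p^2\,(\omega_p+A_p-2p^2)}{2p^2(\omega_p+A_p)} .
\end{equation}
As a function of $t_p$, the right side has derivative $\cO(|p|^{-4})$ on the segment from $t_p$ to $\gamma$. At $\gamma$, it equals the summand in (\ref{eq:Etilde}). By Lemma \ref{lm:two} iii), the constants therefore add up to $\wt E_N+\cO(\eta)$.

We are left with $\sum_p\min(\omega_p,L)d_p^*d_p$. We have $|\min(\omega_p,L)-\min(\eps_p,L)|\leq C_L\eta$, since the difference vanishes for $p^2\geq2L$. By (\ref{eq:dN}), the operator differs from $\cQ_L$ by at most $C_L\eta(\cN_++1)$.
\end{proof}

\section{Bounds on excitation vectors}\label{sec:cond}

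We need trial states with the following properties. They are constructed in Section \ref{sec:trial}, which uses only Section \ref{sec:fock} and Lemma \ref{lm:two}.

\begin{theorem}\label{thm:trial}
Let $L\geq1$ and let $m\geq1$ be such that $\lambda_{m-1}\leq L$. If $\eta$ is small enough, depending on $L$, there are orthonormal $\Psi_0,\dots,\Psi_{m-1}$ in the form domain of $H_N$ with
\[
\big|\langle\Psi_i,(H_N-\wt E_N)\Psi_k\rangle-\lambda_i\delta_{ik}\big|\leq C_L\eta,\qquad\langle\Psi_i,(\cN_++1)^2\Psi_i\rangle\leq C_L .
\]
\end{theorem}

Taking $L=m=1$, we obtain
\begin{equation}\label{eq:up}
E_N\leq\wt E_N+C\leq\gamma N/2+C .
\end{equation}
From now on, we write $\cG=H_N-E_N+1$. The next lemma describes the gas after one particle has been removed. It serves a purpose similar to that of the second moment estimates in \cite{NRS}, but it holds on the whole form domain.

\begin{lemma}\label{lm:remove}
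For every $\Psi$ in the form domain of $H_N$,
\begin{equation}\label{eq:remove}
\sum_{p\in\Lambda^*}\langle\psi_p,(H_{N-1}-E_{N-1})\psi_p\rangle\leq C\langle\cG\rangle .
\end{equation}
Here $H_{N-1}$ has the same potential $v$. Moreover, for any weights $0\leq\mu_p\leq\mu$,
\begin{equation}\label{eq:second}
\sum_{p\in\Lambda^*}\mu_p\|\nabla_2\psi_p\|^2\leq C\sum_{p\in\Lambda^*}\mu_p\|\psi_p\|^2+\frac{C\mu}N\langle\cG\rangle .
\end{equation}
\end{lemma}

\begin{proof}
Dropping the terms of $H_N$ that involve $x_1$, we get $\sum_p\langle\psi_p,H_{N-1}\psi_p\rangle\leq\langle H_N\rangle$. Hence $E_{N-1}\leq E_N$, and (\ref{eq:remove}) follows once we show that $E_N\leq E_{N-1}+C$.

To bound $E_N$ we may use trial functions that are not symmetric. Indeed, replacing a function by the square root of its symmetrized density does not increase the energy. Let $\Theta$ be a normalized real ground state of $H_{N-1}$. In the spirit of \cite{Dy}, we try $\chi(x,Y)\Theta(Y)$, where $Y=(y_1,\dots,y_{N-1})$ and $\chi=\min_jf(x-y_j)$. By the equation for $\Theta$, the form of $H_N-E_{N-1}$ on this function equals
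\[
\int\Theta^2\Big(|\nabla_x\chi|^2+|\nabla_Y\chi|^2+\sum_jv(x-y_j)\chi^2\Big)dx\,dY .
\]
The bracket is at most $\sum_j(2|\nabla f|^2+vf^2)(x-y_j)$, so the integral is at most $N\fe\|f\|_2^2\leq C$. For each $Y$, the set of $x$ with $\chi<1/2$ has measure at most $4N\|w\|_2^2\leq1/2$. Thus $\|\chi\Theta\|^2\geq1/8$, which proves (\ref{eq:remove}).

Since $\psi_p$ is symmetric, $(N-1)\|\nabla_2\psi_p\|^2\leq\langle\psi_p,H_{N-1}\psi_p\rangle$. Now (\ref{eq:second}) follows from $E_{N-1}\leq CN$ and from (\ref{eq:remove}), whose summands are non-negative.
\end{proof}

Next we prove a rough condensation estimate. It is a version of the result of \cite{LS} that is uniform in $v$.

\begin{lemma}\label{lm:rough}
For every $\delta>0$ there is $C_\delta$ such that, if $\eta$ is small enough depending on $\delta$,
\[
\cN_+\leq\delta N+C_\delta(H_N-E_N).
\]
\end{lemma}

\begin{proof}
Otherwise there is a sequence of triples $(N,v,\Psi)$ with $\eta\to0$, $\|\Psi\|=1$, $\langle\cN_+\rangle\geq\delta N$ and $\langle\cG\rangle=o(N)$. By (\ref{eq:up}), $\langle H_N\rangle/N\leq\gamma/2+o(1)$. In particular, $\|\nabla_1\Psi\|\leq C$.

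We fix $1\leq M\leq K$ and apply Lemma \ref{lm:square} with the first of the two functions
\[
\Phi_2=\sum_{|p|,|q|\leq M}e^{i(p+q)\cdot x_2}\psi_{p,q},\qquad\Phi_2'=\sum_{|p|\leq K}e^{ip\cdot x_2}\psi_p .
\]
These sums include zero momenta. In (\ref{eq:square}), we drop the square containing $v$ and the squares with $|p|>K$. We expand the other squares and drop the non-negative terms proportional to $\|\Phi_j\|^2$. The terms with two different $\Phi_j$ cancel the part of $\kappa$ with $|p|\leq K$; let $\kappa^>$ be the rest of $\kappa$. Since $\|w\|_2\to0$ and $t_p-\gamma\to0$ for fixed $p$, we obtain
\begin{equation}\label{eq:rough}
\begin{split}
\frac{\langle H_N\rangle}N\geq\;&\sum_{|p|\leq K}p^2\|\psi_p\|^2+\gamma\Big[\re\langle\Phi_2',\Phi_2\rangle-\frac12\|\Phi_2\|^2\Big]\\
&-|\langle\Phi_2,\kappa^>_{23}\Phi_3\rangle|-o(1).
\end{split}
\end{equation}
The first sum is at least $\delta-CK^{-2}$. By (\ref{eq:kappa}) and the Sobolev inequality in $x_3$,
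\[
|\langle\Phi_2,\kappa^>_{23}\Phi_3\rangle|\leq\langle\Phi_2,|\kappa^>_{23}|\Phi_2\rangle\leq C\|\kappa^>\|_2\big(\|\Phi_2\|^2+\|\nabla_3\Phi_2\|^2\big)\leq C_MK^{-1/2}.
\]

By (\ref{eq:second}) with $\mu_p=(1+p^2)\mathbf 1_{|p|\leq K}$,
\[
\sum_{|p|\leq K}\sum_q(1+p^2)(1+q^2)\|\psi_{p,q}\|^2\leq C+o(1),
\]
with $C$ independent of $K$. At fixed $p+q$, the sum of $(1+p^2)^{-1}(1+q^2)^{-1}$ is at most $C$. Its part with $\max(|p|,|q|)>M$ is at most $CM^{-1/2}$. The Cauchy-Schwarz inequality thus gives
\[
\|\Phi_2\|\leq C+o(1),\qquad\|\Phi_2'-\Phi_2\|\leq CM^{-1/4}+o(1).
\]
Finally, with $\alpha_x=\sum_{|p|\leq M}e^{ip\cdot x}a_p$,
\[
\begin{split}
N(N-1)\|\Phi_2\|^2&=\int\|\alpha_x^2\Psi\|^2dx\geq\int\langle(\alpha_x^*\alpha_x)^2\rangle\,dx-C_MN\\
&\geq\Big(\sum_{|p|\leq M}\langle a_p^*a_p\rangle\Big)^2-C_MN .
\end{split}
\]
Hence $\|\Phi_2\|^2\geq1-CM^{-2}-o(1)$. Passing to the limit in (\ref{eq:rough}), we find $\delta\leq CM^{-1/4}+C_MK^{-1/2}$. This is false if first $M$ and then $K$ is chosen large.
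\end{proof}

\begin{prop}\label{prop:cond}
We have $|E_N-\wt E_N|\leq C$ and
\begin{equation}\label{eq:cond}
\cN_++N^{-1}\cK\cN_++\cD+\cQ^{1/4}\leq C\cG .
\end{equation}
Moreover, $\cA_L+\cQ_L\leq C_L\cG$ for every $L\geq1$.
\end{prop}

\begin{proof}
We use (\ref{eq:second}) with $\mu_p=\mathbf 1_{p\neq0}$. With (\ref{eq:count}) and $\cK\leq CN\cG$, this gives
\begin{equation}\label{eq:KN}
N^{-1}\cK\cN_+\leq C(\cN_++\cG).
\end{equation}
Lemma \ref{lm:rough} also holds for $N-1$ particles. We apply it to $\psi_p$ and sum over $p\neq0$. By (\ref{eq:count}) and (\ref{eq:remove}), we obtain, for every $\delta>0$ and $\eta$ small enough,
\begin{equation}\label{eq:N2}
N^{-1}(\cN_++1)^2\leq\delta\cN_++C_\delta\cG .
\end{equation}
For $0<\theta<1$, the definition (\ref{eq:D}) gives
\[
\cD\leq(\eta+\theta)(\cN_++1)+\theta N^{-1}\cK\cN_++\theta^{-1}N^{-1}(\cN_++1)^2 .
\]
With (\ref{eq:KN}), and (\ref{eq:N2}) for $\delta=\theta^2$, we get $\cD\leq C\theta\cN_++C_\theta\cG$ for $\eta$ small enough.

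We now use (\ref{eq:diag}) with $L=1$. By (\ref{eq:dN}) and (\ref{eq:up}),
\[
\cA_1+c\cN_+\leq H_N-\wt E_N+C+C\cD\leq C\theta\cN_++C_\theta\cG .
\]
Fixing $\theta$ small, we conclude that $\cA_1+\cN_+\leq C\cG$. The bounds for $\cK\cN_+/N$ and $\cD$ follow. Evaluating (\ref{eq:diag}) in a ground state gives $E_N\geq\wt E_N-C$. The bound on $\cA_L+\cQ_L$ also follows from (\ref{eq:diag}).

It remains to bound $\cQ^{1/4}$. Since $\omega_p-1\geq p^2/4$, the definition of $Z_p$ with $L=1$ and (\ref{eq:r}) imply
\[
\sum_p|p|^{1/2}\|d_p\xi\|^2\leq C\langle\cA_1\rangle+C\sum_p|p|^{-7/2}\,N^{-1}\langle(\cN_++1)^2\rangle\leq C\langle\cG\rangle .
\]
The operators $d_p^*d_p$ commute and have integer eigenvalues. Hence $\cQ^{1/4}\leq\sum_p\eps_p^{1/4}d_p^*d_p\leq C\cG$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

The bound (\ref{eq:BEC}) is part of Proposition \ref{prop:cond}. To prove (\ref{eq:main}), we write $\cH=H_N-\wt E_N$ and fix $\zeta$, depending only on $j$ and $\Gamma$, with $\zeta\geq\lambda_j+1$. Let $L\geq\zeta+1$ be a large number, to be chosen in terms of $\zeta$ and $\Gamma$.

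Since $\eps_p\geq p^2$, at most $C_L$ of the $\lambda_i$ lie below $L$. Hence there is an interval $(\mu,\mu+c_L)\subset(L-1,L)$ that contains none of them. Let $\Pi$ be the spectral projection of $\cQ$ for $[0,\mu]$, let $m>j$ be its rank, and let $\Pi^\perp=1-\Pi$. Then $\Pi$ commutes with $\cQ_L$, and
\begin{equation}\label{eq:gap}
(\cQ_L-\mu)\Pi\leq0,\qquad(\cQ_L-\mu)\Pi^\perp\geq c_L'(\cQ_L+1)\Pi^\perp .
\end{equation}
Let $\Psi_0,\dots,\Psi_{m-1}$ be the states of Theorem \ref{thm:trial}, let $Y$ be their span, and let $\xi_i=U_N\Psi_i$. The min-max principle gives
\[
E_N^{(j)}\leq\wt E_N+\lambda_j+C_L\eta .
\]
We prove the lower bound in three steps.

{\it Step 1: $\cA_L$ is small on $Y$.} By Proposition \ref{prop:cond}, the expectations of $\cG$ and of $\cK\cN_+/N$ in $\Psi_i$ are at most $C_L$. Since $\langle\cN_+^{3/2}\cK^{1/2}\rangle\leq\langle\cN_+^2\rangle^{1/2}\langle\cK\cN_+\rangle^{1/2}$, it follows that
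\begin{equation}\label{eq:Dsmall}
\langle\Psi_i,\cD\Psi_i\rangle\leq C_L\eta .
\end{equation}
Therefore (\ref{eq:diag}) gives
\[
\sum_{i<m}\Big[\langle\Psi_i,\cA_L\Psi_i\rangle+\langle\xi_i,(\cQ_L-\mu)\xi_i\rangle\Big]\leq\sum_{i<m}(\lambda_i-\mu)+C_L\eta .
\]
The $\xi_i$ are orthonormal and $(\cQ_L-\mu)\Pi\leq0$. Hence
\[
\sum_{i<m}\langle\xi_i,(\cQ_L-\mu)\Pi\xi_i\rangle\geq\mathrm{Tr}\,(\cQ_L-\mu)\Pi=\sum_{i<m}(\lambda_i-\mu).
\]
Subtracting and using (\ref{eq:gap}), we obtain
\begin{equation}\label{eq:Asmall}
\langle\Psi_i,\cA_L\Psi_i\rangle+\|(\cQ_L+1)^{1/2}\Pi^\perp\xi_i\|^2\leq C_L\eta .
\end{equation}

{\it Step 2: the off-diagonal block.} The projection $\Pi'$ onto $U_NY$ has the same rank as $\Pi$. Thus $\|\Pi-\Pi'\|_{\rm HS}^2=2\sum_i\|\Pi^\perp\xi_i\|^2\leq C_L\eta$. Let $\Xi\perp Y$ be in the form domain and let $\chi=U_N\Xi$. Then
\begin{equation}\label{eq:Pichi}
\|\Pi\chi\|\leq C_L\eta^{1/2}\|\Xi\| .
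\end{equation}
By (\ref{eq:diag}),
\[
\langle\Xi,\cH\Psi_i\rangle=\langle\Xi,\cA_L\Psi_i\rangle+\langle\Pi\chi,\cQ_L\Pi\xi_i\rangle+\langle\chi,\cQ_L\Pi^\perp\xi_i\rangle+\langle\Xi,\cE_L\Psi_i\rangle .
\]
We apply the Cauchy-Schwarz inequality for the non-negative forms $\cA_L$, $\cQ_L$ and $C_L\cD\pm\cE_L$. With (\ref{eq:Dsmall}), (\ref{eq:Asmall}), (\ref{eq:Pichi}) and Proposition \ref{prop:cond}, we find
\begin{equation}\label{eq:off}
|\langle\Xi,\cH\Psi_i\rangle|\leq C_L\eta^{1/2}\langle\Xi,\cG\Xi\rangle^{1/2}.
\end{equation}

{\it Step 3: the complement of $Y$.} By Proposition \ref{prop:cond}, there is $C_0$, independent of $L$, with $\cH\geq\cG-C_0$ and $\cQ^{1/4}\leq C_0\cG$. For $\eta$ small enough, (\ref{eq:Pichi}) gives
\[
C_0\langle\Xi,\cG\Xi\rangle\geq(L-1)^{1/4}\|\Pi^\perp\chi\|^2\geq\tfrac12(L-1)^{1/4}\|\Xi\|^2 .
\]
We choose $L$ with $(L-1)^{1/4}\geq4C_0(C_0+\zeta)$. Then
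\[
\langle\Xi,\cH\Xi\rangle\geq\tfrac12\langle\Xi,\cG\Xi\rangle+\zeta\|\Xi\|^2 .
\]
Every $\Psi$ in the form domain can be written as $\sum_{i<m}z_i\Psi_i+\Xi$ with $\Xi\perp Y$. We absorb the mixed terms (\ref{eq:off}) into $\frac12\langle\Xi,\cG\Xi\rangle$ and obtain
\begin{equation}\label{eq:final}
\langle\Psi,\cH\Psi\rangle\geq\sum_{i<m}\lambda_i|z_i|^2+\zeta\|\Xi\|^2-C_L\eta\|\Psi\|^2 .
\end{equation}
If $\Psi$ is orthogonal to $\Psi_0,\dots,\Psi_{j-1}$, the right side is at least $(\lambda_j-C_L\eta)\|\Psi\|^2$. By the min-max principle, $E_N^{(j)}\geq\wt E_N+\lambda_j-C_L\eta$. This proves Theorem \ref{thm:main}. \qed

\begin{proof}[Proof of Corollary \ref{cor:GP}]
Let $a=\fa/N$ and let $v$ be supported in $|x|<r$, with $r=C/N$. Then $R\leq C/N$. Let $f_0$ be the zero-energy scattering solution of $v$ on $\bR^3$. It solves $(-2\Delta+v)f_0=0$ in the form sense, it satisfies $0\leq f_0\leq1$, and $f_0=1-a/|x|$ for $|x|\geq r$ \cite[Appendix C]{LSSY}.

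The function $G_0=G-1/(4\pi|x|)$ is smooth and even on $[-1/2,1/2]^3$. Let $\theta$ be smooth, with $\theta(x)=0$ for $|x|\leq1$ and $\theta(x)=1$ for $|x|\geq2$. We set
\[
\ph(x)=f_0(x)-4\pi a\,\theta(x/r)\big(G_0(x)-G_0(0)\big).
\]
For $|x|\geq2r$, we have $\ph=1+4\pi aG_0(0)-4\pi aG$, so $\ph$ is periodic. Since $G_0(x)-G_0(0)=\cO(x^2)$, we have, in the form sense,
\[
(-2\Delta+v)\ph=8\pi a+\cO(N^{-1})\mathbf 1_{|x|\leq2r}.
\]
Also, $\int\ph=1+4\pi aG_0(0)+\cO(N^{-3})$ and $\|\ph-1\|_2\leq C/N$. Testing the equation with $\ph$ shows that $\gamma\leq C$. Testing it with $f$, and using (\ref{eq:EL}) and Lemma \ref{lm:two}, we get
\[
\fe\big(1+4\pi aG_0(0)+\cO(N^{-2})\big)=8\pi a+\cO(N^{-4}).
\]
Thus $\gamma=8\pi\fa+\cO(N^{-1})$ and $\binom N2\fe=4\pi\fa(N-1)+e_\Lambda\fa^2+\cO(N^{-1})$. The $\lambda_j$ and the sum in (\ref{eq:Etilde}) are Lipschitz functions of $\gamma\in[0,\Gamma]$; see (\ref{eq:const}). The claim now follows from Theorem \ref{thm:main}.
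\end{proof}

{\it Remark:} The bound (\ref{eq:final}) also controls eigenvectors. For a normalized ground state $\Psi$, its left side is $\cO(\eta)$. Hence $\|\Psi-e^{i\theta}\Psi_0\|^2\leq C\eta$ for some $\theta\in\bR$. As the next section shows, $\Psi_0$ is a normalized pair product $\prod_{i<j}g(x_i-x_j)$.

\section{Analysis of the trial states}\label{sec:trial}

In this section we prove Theorem \ref{thm:trial}. Our trial states are products of a Jastrow factor \cite{Ja} and a polynomial in the Fourier modes of the density. The description of the excitations in these variables goes back to Bogoliubov and Zubarev \cite{BZ}. In contrast to \cite{BCOPS}, the Jastrow factor carries the correlations on all length scales.

By Lemma \ref{lm:two}, $s_p\geq-C\eta$. We can therefore define $\sigma_p=(\sqrt{1+4s_p}-1)/2$. Then
\begin{equation}\label{eq:sigma}
s_p=\sigma_p+\sigma_p^2,\qquad|\sigma_p|\leq C|p|^{-2},\qquad\sigma_p\geq-C\eta .
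\end{equation}
We set
\[
u(x)=\sum_{p\in\Lambda_+^*}\sigma_p^2e^{ip\cdot x},\qquad g=f\Big(1+\frac uN\Big),\qquad J_n=\prod_{1\leq i<j\leq n}g_{ij}.
\]
By the Hausdorff-Young inequality, $\|u\|_\infty+\|\nabla u\|_8+\|\Delta u\|_2\leq C$. We write $k=g-1$ and $h=g^2-1$. By (\ref{eq:sigma}),
\begin{equation}\label{eq:k}
k=k_0-\frac{wu}N,\qquad k_0(x)=-\frac1N\sum_{p\in\Lambda_+^*}\sigma_pe^{ip\cdot x}.
\end{equation}
Lemma \ref{lm:two} gives $-1\leq k,h\leq C/N$ and
\begin{equation}\label{eq:kh}
\begin{gathered}
\|k\|_{8/3}+\|h\|_{8/3}+\|\nabla k\|_{4/3}+\|\nabla k\|_2^2+\|\nabla(wu)\|_{4/3}\leq C/N,\\
|\wh k(0)|+|\wh h(0)|+\sup_{p\neq0}|\wh h(p)+2\sigma_p/N|\leq C/N^2 .
\end{gathered}
\end{equation}

\subsection{Analysis of $J_n$}

We regard Lebesgue measure on $\Lambda^n$ as a probability measure, with expectation $\bE$. We use two standard inequalities for independent, identically distributed, centered random variables $X_1,\dots,X_n$, with $n\leq N$. If they take values in a Hilbert space and $\|X_j\|\leq b$, Hoeffding's inequality \cite{Pi} gives, with a universal $c>0$,
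\begin{equation}\label{eq:hoef}
\bE\exp\Big(\frac{c}{Nb^2}\Big\|\sum_jX_j\Big\|^2\Big)\leq2 .
\end{equation}
If they are real and $q\geq2$, Rosenthal's inequality \cite{Ro} states that
\begin{equation}\label{eq:ros}
\bE\Big|\sum_jX_j\Big|^q\leq C_q\Big[(N\,\bE X_1^2)^{q/2}+N\,\bE|X_1|^q\Big].
\end{equation}

The next lemma allows us to estimate integrals against $J_n^2$ by H\"older's inequality. It is a uniform bound on a classical partition function. For fixed Coulomb and Riesz kernels, bounds of this kind are proved in \cite{DGR,WZ}; decoupling is also used in \cite{DGR}. Our kernel depends on $N$, and we give a direct proof.

\begin{lemma}\label{lm:J}
For all $n\leq N$, we have $\|J_n\|_2\geq c$ and $\|J_n\|_{40}\leq C$.
\end{lemma}

\begin{proof}
For $x\in\Lambda$ and $Y\in\Lambda^n$, let
\[
\delta(x)=\prod_{j=1}^ng(x-y_j)^2-1,\qquad S(x)=\sum_{j=1}^nh(x-y_j),\qquad T(x)=\sum_{j=1}^nh(x-y_j)^2 .
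\]
We replace the factors $1+h$ by $e^h$ one at a time. Since $-1\leq h\leq C/N$, all partial products are bounded, and so
\begin{equation}\label{eq:tele}
|1+\delta-e^S|\leq CT .
\end{equation}
By Jensen's inequality and (\ref{eq:kh}), $\int(1+\delta)dx\geq1-C/N$. Hence $\|J_{n+1}\|_2^2\geq(1-C/N)\|J_n\|_2^2$, which gives the lower bound.

For the upper bound we use $J_n\leq\exp(\sum_{i<j}k_{ij})$. For $0<\tau\leq1$, we decompose
\[
k=\wh k(0)+k'+k'',\qquad k'(x)=-\frac1N\sum_{p\in\Lambda^*_+}e^{-\tau p^2}(\sigma_p)_+e^{ip\cdot x}.
\]
The constant contributes at most $C$ to $\sum_{i<j}k_{ij}$. The Fourier coefficients of $k'$ are non-positive, so $\sum_{i<j}k'_{ij}\leq-nk'(0)/2\leq C_\tau$. The remainder has mean zero and equals
\[
k''=\big(k-e^{\tau\Delta}k\big)+\big(e^{\tau\Delta}k-\wh k(0)-k'\big).
\]
By Lemma \ref{lm:two} i), the first bracket is at most $C/N$. By (\ref{eq:k}), its $L^2$ norm is at most $C(\tau^{1/4}+N^{-1})/N$. By (\ref{eq:sigma}) and (\ref{eq:k}), the second bracket is bounded in absolute value by $C_\tau\eta/N$. For $\eta$ small enough, depending on $\tau$, we thus have
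\[
k''\leq C/N,\qquad\|k''\|_2\leq C\tau^{1/4}/N,
\]
with $C$ independent of $\tau$.

The sum $\sum_{i<j}k''_{ij}$ is the average of $2\sum_{i\in I,\,j\notin I}k''_{ij}$ over all $I\subset\{1,\dots,n\}$. By Jensen's inequality, it suffices to bound $\bE\exp(80\sum_{i\in I,\,j\notin I}k''_{ij})$ uniformly in $I$. The function $\ph(x)=80\sum_{j\notin I}k''(x-x_j)$ has mean zero and is at most $C$. Hence $\int e^\ph\leq1+C\|\ph\|_2^2$. Integrating first over the $x_i$ with $i\in I$, we get
\[
\bE\exp\Big(\sum_{i\in I}\ph(x_i)\Big)\leq\bE\exp\big(CN\|\ph\|_2^2\big).
\]
We apply (\ref{eq:hoef}) in $L^2(\Lambda)$, with $b=C\tau^{1/4}/N$. If $\tau$ is fixed small enough, the right side is at most $2$.
\end{proof}

From now on, $Z$ denotes non-negative functions of $Y$ that may change from line to line and satisfy $\bE Z^q\leq C_q$ for all $1\leq q<\infty$.

\begin{lemma}\label{lm:delta}
The functions $\delta$ and $S$ defined above satisfy
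\[
\|\delta\|_{L^2(dx)}\leq N^{-1/2}Z,\qquad\|\delta-S\|_{L^1(dx)}\leq N^{-1}Z,\qquad\sup_x\bE|\delta(x)|^{10/3}\leq CN^{-5/3}.
\]
\end{lemma}

\begin{proof}
We have $S\leq C$ and $|\delta|\leq C$. Thus (\ref{eq:tele}) implies
\[
|\delta|\leq C\big(|S|+\min(1,T)\big),\qquad|\delta-S|\leq C(S^2+T).
\]
By (\ref{eq:kh}) and (\ref{eq:hoef}), $\int T\,dx\leq C/N$ and $\|S\|_{L^2(dx)}\leq N^{-1/2}Z$. This proves the first two bounds. Since $|h|\leq1$, we have $\|h\|_q^q\leq CN^{-8/3}$ for $q\geq8/3$. Hence (\ref{eq:ros}) gives $\bE|S(x)|^{10/3}\leq CN^{-5/3}$. Finally,
\[
\bE\min(1,T(x))^{10/3}\leq\bE\,T(x)^2\leq N\|h\|_4^4+N^2\|h\|_2^4\leq CN^{-5/3}.\qedhere
\]
\end{proof}

\subsection{Analysis of $J_NF$}

For $p\in\Lambda_+^*$, let $\rho_p=N^{-1/2}\sum_je^{ip\cdot x_j}$. By a polynomial we mean a polynomial in the $\rho_p$ whose degree, coefficients and momenta are bounded by a fixed constant. All estimates below may depend on this constant. Since $\bar\rho_p=\rho_{-p}$, the function $|F|^2$ is a polynomial whenever $F$ is.

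We single out $l\leq3$ particles and call the remaining variables $Y$. We expand a polynomial $F$ in the increments $N^{-1/2}e^{ip\cdot x_i}$, $i\leq l$, and group the terms according to the variables that occur. This gives
\begin{equation}\label{eq:FI}
F=\sum_{I\subset\{1,\dots,l\}}F_I\big((x_i)_{i\in I},Y\big),\qquad|F_I|\leq N^{-|I|/2}Z .
\end{equation}

\begin{prop}\label{prop:JF}
Let $F$ be a polynomial. Then $\Psi=J_NF$ is in the form domain of $H_N$, it satisfies $\|(\cN_++1)\Psi\|\leq C$, and
\begin{equation}\label{eq:JF}
\langle\Psi,(H_N-\wt E_N)\Psi\rangle=\int J_N^2\sum_{j=1}^N|\nabla_jF|^2+\cO(\eta).
\end{equation}
\end{prop}

\begin{proof}
Since $g\in H^1\cap L^\infty$ and $\int vg^2<\infty$, the function $\Psi$ is in the form domain. By Lemma \ref{lm:J}, $\|\Psi\|\leq C$.

{\it The number of excitations.} We write
\[
\Psi=(1+k_{12})\,J_{N-2}(Y)\,(1+\delta'(x_1))(1+\delta'(x_2))F,
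\]
where $\delta'=\sqrt{1+\delta}-1$ satisfies $|\delta'|\leq|\delta|$. The part containing $k_{12}$ has norm at most $C/N$. We expand the other part with (\ref{eq:FI}). The projection $Q_1Q_2$ annihilates all terms that do not depend on both $x_1$ and $x_2$. By Lemma \ref{lm:delta}, each remaining term has norm at most $N^{-1}\|J_{N-2}Z\|_2\leq C/N$. Thus $\|Q_1Q_2\Psi\|\leq C/N$, and (\ref{eq:count}) gives $\|(\cN_++1)\Psi\|\leq C$.

{\it An identity for the energy.} For $\theta\in H^1\cap L^\infty$, we use (\ref{eq:EL}) with $\ph=(1+u/N)g\theta$. After an integration by parts, we find
\begin{equation}\label{eq:W}
\int\big(2\nabla g\cdot\nabla(g\theta)+vg^2\theta\big)=\int\Big(\fe g^2+\frac2NW\Big)\theta,\qquad W=-gf\Delta u-2g\nabla f\cdot\nabla u .
\end{equation}
Let $B=g\nabla g=\frac12\nabla h$. Below, division by $g_{ij}$ means that this factor is omitted. We have
\[
\begin{split}
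|\nabla_1\Psi|^2=\;&J_N^2|\nabla_1F|^2+\sum_{j\geq2}\Big[|\nabla g|_{1j}^2|\Psi/g_{1j}|^2+B_{1j}\cdot\nabla_1|\Psi/g_{1j}|^2\Big]\\
&-\sum_{i,j\geq2,\;i\neq j}B_{1i}\cdot B_{1j}\,|\Psi/(g_{1i}g_{1j})|^2 .
\end{split}
\]
We add $\frac12\sum_jv_{1j}|\Psi|^2$ and apply (\ref{eq:W}) in $x_1$, with $\theta=|\Psi/g_{1j}|^2$. As in \cite[Section 2]{BCOPS}, this leads to
\begin{equation}\label{eq:jas}
\langle\Psi,H_N\Psi\rangle=\binom N2\fe\|\Psi\|^2+\int J_N^2\sum_j|\nabla_jF|^2+\mathrm T_2-\mathrm T_3,
\end{equation}
with
\[
\begin{split}
\mathrm T_2&=(N-1)\int W_{23}(1+h_{12})(1+h_{13})\,y\;dx_1dx_2dx_3,\\
\mathrm T_3&=N(N-1)(N-2)\int B_{12}\cdot B_{13}\,(1+h_{23})\,y\;dx_1dx_2dx_3,\\
y(x_1,x_2,x_3)&=\int J_{N-3}^2(Y)\prod_{i=1}^3(1+\delta(x_i))\,|F|^2\,dY .
\end{split}
\]
We expand the product in $y$, and we expand $|F|^2$ as in (\ref{eq:FI}). Then we apply H\"older's inequality in $Y$, with exponent $10/3$ for each factor $\delta$ and exponent $20$ for $J_{N-3}^2$ and for $Z$. By Lemmas \ref{lm:J} and \ref{lm:delta},
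\begin{equation}\label{eq:y}
y=\sum_{I\subset\{1,2,3\}}y_I\big((x_i)_{i\in I}\big),\qquad\|y_I\|_\infty\leq CN^{-|I|/2}.
\end{equation}
In particular, $\|\Psi\|^2=y_\emptyset+\cO(N^{-1/2})$. We introduce the linear functional
\[
\ell(\ph)=N\int\ph_{23}\big(h_{23}\,y_\emptyset+y_{\{2,3\}}\big)dx_2dx_3 .
\]
By (\ref{eq:kh}) and (\ref{eq:y}), $|\ell(\ph)|\leq C\|\ph\|_{8/5}$. We will not have to compute $\ell$, because the term $\ell(-\Delta u)$ cancels in $\mathrm T_2-\mathrm T_3$.

{\it The term $\mathrm T_3$.} We have $\int B=0$ and $\|B\|_{4/3}\leq C/N$. In the part of $\mathrm T_3$ without $h_{23}$, only $I=\{2,3\}$ and $I=\{1,2,3\}$ contribute, and the latter contributes $\cO(N^{-1/2})$. In the part with $h_{23}$, every $I\neq\emptyset$ contributes $\cO(N^{-1/2})$, since by Young's inequality
\[
\int|B_{12}||B_{13}||h_{23}|\leq\|B\|_{4/3}^2\|h\|_2\leq CN^{-3}.
\]
With the notation $(B\star B)(z)=\int B(x)\cdot B(x+z)dx$, we conclude that
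\[
\mathrm T_3=\ell(N^2B\star B)+\cO(N^{-1/2}).
\]
By (\ref{eq:k}), $B-\nabla k_0=k\nabla k-\nabla(wu)/N$. Since $\|k\nabla k\|_{8/7}\leq\|k\|_{8/3}\|\nabla k\|_2$, we have $\|B-\nabla k_0\|_{8/7}\leq CN^{-3/2}$. Moreover, $\|\nabla k_0\|_{4/3}\leq C/N$ and $N^2\,\nabla k_0\star\nabla k_0=-\Delta u$. Young's inequality now gives $\|N^2B\star B+\Delta u\|_{8/5}\leq CN^{-1/2}$. Hence
\begin{equation}\label{eq:T3}
\mathrm T_3=\ell(-\Delta u)+\cO(N^{-1/2}).
\end{equation}

{\it The term $\mathrm T_2$.} By (\ref{eq:y}) and $\|h\|_2\leq C/N$, we have, uniformly in $x_2,x_3$,
\[
\int(1+h_{12})(1+h_{13})\,y\,dx_1=y_\emptyset+z(x_2)+z'(x_3)+y_{\{2,3\}}+\cO(N^{-3/2}),
\]
with functions $z,z'$ bounded by $CN^{-1/2}$. Since $gf=1+h-gfu/N$,
\[
W=-(1+h)\Delta u+N^{-1}gfu\Delta u-2g\nabla f\cdot\nabla u .
\]
We treat the three terms in turn, up to errors $\cO(N^{-1/2})$. The first contributes $\ell(-\Delta u)$ to $\mathrm T_2$, because $\int\Delta u=0$ and $\|h\Delta u\|_1\leq C/N$. The second contributes $y_\emptyset\int u\Delta u$, because $\|gf-1\|_2\leq C/N$. The third contributes $-2Ny_\emptyset\int\nabla f\cdot\nabla u$, because $\|\nabla f\|_{4/3}\leq C/N$, $\|k\nabla f\|_{8/7}\leq CN^{-3/2}$ and $\|\nabla u\|_8\leq C$. With (\ref{eq:T3}), we obtain
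\[
\mathrm T_2-\mathrm T_3=\|\Psi\|^2\sum_{p\in\Lambda_+^*}p^2\sigma_p^2(2s_p-\sigma_p^2)+\cO(N^{-1/2}).
\]
By (\ref{eq:sigma}), the summand equals
\[
p^2(2\sigma_p^3+\sigma_p^4)=p^2(\sigma_p-s_p+s_p^2)=\frac12\Big[\sqrt{|p|^4+2t_pp^2}-p^2-t_p+\frac{t_p^2}{2p^2}\Big].
\]
The expression on the left shows that its derivative in $t_p$ is $\cO(|p|^{-4})$. By Lemma \ref{lm:two} iii), replacing $t_p$ by $\gamma$ changes the sum by $\cO(\eta)$. Inserting this in (\ref{eq:jas}) proves (\ref{eq:JF}).
\end{proof}

\subsection{Proof of Theorem \ref{thm:trial}}

We first show that the $\rho_p$ are approximately Gaussian under the weight $J_N^2$. For a polynomial $F$ and $n\in\{N-1,N\}$, let $[F]_n=\int J_n^2F$, where $\rho_p=N^{-1/2}\sum_{j\leq n}e^{ip\cdot x_j}$. We write $\partial_p$ for the derivative with respect to the variable $\rho_p$. Then
\[
F(x,Y)=F(Y)+N^{-1/2}\sum_qe^{iq\cdot x}\partial_qF(Y)+\cO(N^{-1}Z).
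\]
Lemmas \ref{lm:J} and \ref{lm:delta} give $[F]_N=[F]_{N-1}+\cO(N^{-1/2})$. By symmetry and the same lemmas,
\[
\begin{split}
[\rho_pF]_N&=\sqrt N\int J_{N-1}^2(Y)\,e^{ip\cdot x}(1+\delta(x))F(x,Y)\,dx\,dY\\
&=[\partial_{-p}F]_{N-1}+N\wh h(p)\,[\rho_pF]_{N-1}+\cO(N^{-1/2}).
\end{split}
\]
Here we replaced $\delta$ by $S$ and used $\int e^{ip\cdot x}S(x)dx=\sqrt N\,\wh h(p)\rho_p(Y)$. For bounded $p$, (\ref{eq:kh}) and Lemma \ref{lm:two} iii) give $1-N\wh h(p)=\eps_p/p^2+\cO(\eta)$. Hence
\[
[\rho_pF]_N=\frac{p^2}{\eps_p}[\partial_{-p}F]_N+\cO(\eta).
\]
Without the error, this is the integration by parts formula for centered Gaussian variables with $\bar\rho_p=\rho_{-p}$ and $\bE_\gamma(\bar\rho_p\rho_q)=\delta_{pq}\,p^2/\eps_p$. Since $c\leq[1]_N\leq C$, induction on the degree shows that
\begin{equation}\label{eq:gauss}
[F]_N/[1]_N=\bE_\gamma F+\cO(\eta).
\end{equation}

By the chain rule,
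\[
\sum_j|\nabla_jF|^2=\sum_pp^2|\partial_pF|^2+N^{-1/2}\sum_{p\neq q}p\cdot q\;\rho_{p-q}\,\partial_pF\,\overline{\partial_qF}.
\]
Let $\Psi_F=J_NF/\|J_N\|_2$. From (\ref{eq:JF}) and (\ref{eq:gauss}) we obtain
\begin{equation}\label{eq:forms}
\begin{split}
\|\Psi_F\|^2&=\bE_\gamma|F|^2+\cO(\eta),\\
\langle\Psi_F,(H_N-\wt E_N)\Psi_F\rangle&=\sum_pp^2\,\bE_\gamma|\partial_pF|^2+\cO(\eta).
\end{split}
\end{equation}

The Wick monomials $F_{\mathbf n}={:}\prod_p\rho_p^{n_p}{:}$ are orthogonal for $\bE_\gamma$, with squared norms $\prod_pn_p!\,(p^2/\eps_p)^{n_p}$. Moreover, $\partial_pF_{\mathbf n}$ is $n_p$ times the Wick monomial in which $n_p$ is lowered by one. Therefore
\[
\sum_pp^2\,\bE_\gamma\big(\overline{\partial_pF_{\mathbf n}}\,\partial_pF_{\mathbf n'}\big)=\delta_{\mathbf n\mathbf n'}\Big(\sum_pn_p\eps_p\Big)\bE_\gamma|F_{\mathbf n}|^2 .
\]
We take the normalized Wick monomials corresponding to $\lambda_0,\dots,\lambda_{m-1}$. Their number, degrees, coefficients and momenta are bounded in terms of $L$ and $\Gamma$. By (\ref{eq:forms}) and polarization, the Gram matrix of the corresponding $\Psi_F$ is $1+\cO(\eta)$, and the matrix of $H_N-\wt E_N$ is $\mathrm{diag}(\lambda_i)+\cO(\eta)$. The Gram-Schmidt procedure changes the latter matrix by $\cO(\eta)$, and it gives $\Psi_0=J_N/\|J_N\|_2$. The bound on $(\cN_++1)^2$ follows from Proposition \ref{prop:JF}. This proves Theorem \ref{thm:trial}. \qed

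\end{document}
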